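\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\pert}[1]{[\![#1]\!]}
\newcommand{\T}{\mathcal T}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Critical regularity for axion electrodynamics]{Null structure and critical global regularity for axion electrodynamics and related scalar-Maxwell systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global regularity and scattering for axion electrodynamics in $1+3$ dimensions, for smooth data that are small only in the scale invariant Sobolev norm. The result holds for every system in which a wave map into a Lie group is coupled to Maxwell fields through a symplectic representation. This includes the dilaton models and the scalar-vector sectors of extended supergravity. The nonlinearity has a second order null structure, and a duality identity shows that its nonperturbative part is skew-adjoint. We remove that part by a unitary operator valued gauge transformation.
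\end{abstract}

\maketitle

\section{Introduction}

The equations of axion electrodynamics \cite{W} on $\R^{1+3}$ are
\begin{equation}\label{axion}
\left\{\begin{aligned}
&\partial_t^2\phi-\Delta\phi=E\cdot B,\\
&\partial_tE-\nabla\times B=-(\partial_t\phi)B-\nabla\phi\times E, &&\nabla\cdot E=-\nabla\phi\cdot B,\\
&\partial_tB+\nabla\times E=0,&&\nabla\cdot B=0,
\end{aligned}\right.
\end{equation}
for a real scalar $\phi$ and an electromagnetic field $(E,B)$. They belong to a family studied by Gaillard and Zumino \cite{GZ}, in which a wave map determines the constitutive law of several Maxwell fields.

Let $\mathcal S$ be a Lie group with a left invariant metric. Its Levi-Civita connection is given on the Lie algebra by skew maps $\Gamma(\mathsf X)$ with $\Gamma(\mathsf X)\mathsf Y-\Gamma(\mathsf Y)\mathsf X=[\mathsf X,\mathsf Y]$. Let $J(a,b)=(b,-a)$ on $\R^{2k}$, and let $\rho:\mathcal S\to Sp(2k,\R)$ be a smooth homomorphism with differential $\rho'$. The unknowns are a map $\phi:\R^{1+3}\to\mathcal S$ and a field $G=(G_1,G_2,G_3)$ with $G_j\in\R^{2k}$. Put $q_0=\phi^{-1}\partial_t\phi$ and $q_j=\phi^{-1}\partial_j\phi$. Summing repeated indices over $1,2,3$, the system is
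\begin{equation}\label{GZ}
\left\{\begin{aligned}
&(\partial_t+\Gamma(q_0))q_0-(\partial_j+\Gamma(q_j))q_j=\Sigma(G,G),\\
&\partial_t(\rho(\phi)G)+\nabla\times(\rho(\phi)JG)=0,\qquad\nabla\cdot(\rho(\phi)G)=0,
\end{aligned}\right.
\end{equation}
where $\ip{\Sigma(G,G),\mathsf X}=\ip{\rho'(\mathsf X)G,G}$.

For $\mathcal S=\R$, $\rho(\phi)(a,b)=(a,b+\phi a)$ and $G=(B,E)$ this is \eqref{axion}. The choice $\rho(\phi)=\operatorname{diag}(e^{-\phi},e^{\phi})$, $G=e^\phi(B,E)$ gives the Maxwell-dilaton system. By the Iwasawa decomposition, $\mathcal S$ can be any symmetric space of noncompact type. Thus \eqref{GZ} includes the axion-dilaton model, and the scalar-vector sector on flat spacetime of ungauged supergravity with three or more supersymmetries (see \cite{LS}). For $G=0$ it is the wave map equation.

Write $u=(q_0,\vec q,G)$. The system is invariant under $u\mapsto\lambda u(\lambda t,\lambda x)$, so the critical space for $u$ is $\dot H^{1/2}(\R^3)$. For \eqref{axion} this means $\phi\in\dot H^{3/2}$ and $\partial_t\phi,E,B\in\dot H^{1/2}$. The conserved energy $\norm u_{L^2}^2$ is supercritical.

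It is a general conjecture that the basic field theories are globally regular for data with small critical Sobolev norm; see Klainerman and Selberg \cite{KS}. For wave maps, Tataru \cite{Ta1} treated the smaller critical Besov space, and Candy and Herr \cite{CH} later gave a proof without null frames. The Sobolev case is due to Tao \cite{Tao1,Tao2} for spheres, and to Klainerman and Rodnianski \cite{KR}, Krieger \cite{Kr} and Tataru \cite{Ta2} for other targets. For theories with gauge fields, the known results require at least four space dimensions. They are due to Rodnianski and Tao \cite{RT}, Krieger and Sterbenz \cite{KrS}, Krieger, Sterbenz and Tataru \cite{KST}, Krieger and Tataru \cite{KrT}, and Gavrus and Oh \cite{GO}. In three dimensions, the Maxwell-Klein-Gordon theorem of Machedon and Sterbenz \cite{MS} is local in time and subcritical.

Much less is known for scalar dependent gauge couplings. Akbar, Gunara, Triyanta and Zen \cite{AGTZ} proved local existence with scalars and potentials in $H^2$. The global existence statement in \cite{MAG} assumes bounded couplings, which excludes \eqref{axion}, and does not concern the critical norm. Vector field methods \cite{K} need smallness of weighted norms of high order. We know of no result at critical regularity for any system \eqref{GZ} in which the two kinds of field interact. We prove the conjecture for all of them.

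\begin{theorem}\label{main}
Given $\mathcal S$ and $\rho$, there is $\varepsilon_0>0$ with the following property. Suppose that smooth data for \eqref{GZ} satisfy the divergence constraint, that $u(0)\in H^\infty=\bigcap_sH^s$, and that $\norm{u(0)}_{\dot H^{1/2}}\le\varepsilon_0$. Then there is a unique global solution with $u\in C^\infty(\R;H^\infty)$. It satisfies
$$
\sup_t\norm{u(t)}_{\dot H^s}\lesssim\norm{u(0)}_{\dot H^s}\quad(\tfrac12\le s\le2),\qquad\norm u_{L^4(\R^{1+3})}\lesssim\norm{u(0)}_{\dot H^{1/2}},
$$
and it scatters in $\dot H^{1/2}$, as $t\to\pm\infty$, to solutions of the free wave and Maxwell equations.
\end{theorem}

As in \cite{Tao2,RT}, this is a regularity theorem. We make no claim about uniqueness or continuous dependence for rough data.

The new difficulty is that a low frequency Maxwell field converts high frequency scalar waves into photons and back. This interaction has no gain in the ratio of the frequencies, and it depends on the direction of propagation. It therefore calls for a gauge transformation that is both microlocal and nonabelian, in a dimension where the $L^2_tL^\infty_x$ Strichartz estimate fails.

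The idea of a microlocal gauge comes from \cite{RT,KrS}. We build ours as a product of unitary factors, a variant of the constructions in \cite{Tao1,ST}, but we order the factors by time frequency. The missing endpoint estimate is replaced by a bilinear estimate, which we derive from the energy flux through light cones. The use of eigenspace projections together with duality to expose null forms is due to D'Ancona, Foschi and Selberg \cite{DFS}. Frequency envelopes and the angular and modulation decompositions follow \cite{Ta1,Tao1,Tao2}.

\section{Preliminaries}

Define symmetric matrices $\alpha^j$ by
$$
(\alpha\cdot\xi)u=(-\xi\cdot\vec q,\ -\xi q_0,\ J\xi\times G).
$$
Let $\mathcal R(\mathsf X)$ act as $\Gamma(\mathsf X)$ on each of $q_0,\dots,q_3$ and as $\rho'(\mathsf X)$ on each $G_j$. Together with the Maurer-Cartan equations, \eqref{GZ} becomes
\begin{gather}
(\partial_t+\alpha\cdot\nabla)u=N(u,u):=-\mathcal R(q_0)u-\mathcal R(q_j)\alpha^ju+(\Sigma(G,G),0,0),\label{sys}\\
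\partial_jq_l-\partial_lq_j=-[q_j,q_l],\qquad\nabla\cdot G=-\rho'(q_j)G_j.\label{con}
\end{gather}
We write $N'(u,u)$ for the right sides in \eqref{con}, and regard $N$ and $N'$ as symmetric complex bilinear maps.

The system \eqref{sys} is semilinear and symmetric hyperbolic. It has a unique local $H^\infty$ solution, which continues as long as $u$ stays bounded. We recover $\phi$ from $\partial_t\phi=\phi q_0$. Then $\phi^{-1}\partial_j\phi=q_j$, since both sides solve the same linear ODE in $t$. The evolution equations in \eqref{GZ} follow, and they preserve the divergence constraint. Hence \eqref{con} persists.

For $\omega\in S^2$ the eigenvalues of $\alpha\cdot\omega$ are $\pm1$ and $0$. The eigenspace for $+1$ is
$$
V_\omega=\{\vec q=-\omega q_0,\ J\omega\times G=G\},
$$
and we let $\Pi(\omega)$ be the orthogonal projection onto it. The projection $\Pi_0(\omega)$ onto the kernel selects the transversal part of $\vec q$ and the longitudinal part of $G$. These parts are determined by \eqref{con}. With $D=\nabla/i$, $\Pi_\pm=\Pi(\pm D/\abs D)$ and $L_\pm=\partial_t\pm i\abs D$, we get $u=u^++u^-+u^0$, where $u^\pm=\Pi_\pm u$ and
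\begin{equation}\label{split}
L_\pm u^\pm=\Pi_\pm N(u,u),\qquad\partial_tu^0=\Pi_0N(u,u),\qquad u^0=m_0(D)N'(u,u).
\end{equation}
Here $m_0$ is smooth off the origin and homogeneous of degree $-1$. We call $u^0$ the \emph{elliptic part}.

The parameters $\lambda,\mu,\nu,\theta,d$ are dyadic, and $u_\lambda=P_\lambda u$ is a Littlewood-Paley piece. The letters $c$ and $C$ denote small and large constants. We write $\norm\cdot_r$ for the $L^r(\R^3)$ norm and $L^pL^r$ for $L^p_tL^r_x$. A \emph{bump} is a symbol whose derivatives are $O(1)$ after its support is rescaled to unit size. It is the Fourier transform of a measure of mass $O(1)$.

A \emph{wave} of sign $\pm$ and frequency $\lambda$ is a function $f\in L^\infty L^2$ with Fourier support in $\abs\xi\approx\lambda$. Its \emph{profile} is $\tilde f=e^{\pm it\abs D}f$, and the \emph{direction} of the mode $\xi$ is $\omega=\pm\xi/\abs\xi$. Complex conjugation reverses the sign and preserves directions.

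Let $Q_{<d}$ be a smooth cutoff of the time frequency of the profile to $[-d,d]$, and put $Q_{\ge d}=1-Q_{<d}$. Then
\begin{equation}\label{Qd}
Q_{\ge d}f(t)=\int h_d(s)e^{\mp is\abs D}L_\pm f(t-s)\,ds,
\end{equation}
where $h_d$ is real and $\abs{h_d(s)}\lesssim_n\ip{ds}^{-n}$ for every $n$.

Let $\mathcal K_\theta$ be a finitely overlapping cover of $S^2$ by caps of radius $c\theta$. For $\kappa\in\mathcal K_\theta$, the symbol $P_\kappa$ denotes any multiplier that is a bump on $\{\abs\xi\approx\lambda,\ \pm\xi/\abs\xi\in C\kappa\}$. It may change from one occurrence to the next. For $f$ of frequency $\lambda$ and $2\le p\le r\le\infty$ we have the standard bounds
\begin{equation}\label{caps}
\begin{gathered}
\Bigl(\sum_\kappa\norm{P_\kappa f}_r^r\Bigr)^{1/r}\lesssim\norm f_r,\qquad\norm{P_\kappa f}_r\lesssim(\lambda^3\theta^2)^{1/p-1/r}\norm{P_\kappa f}_p,\\
\norm{e^{is\abs D}P_\kappa f}_r\lesssim(1+\abs s\lambda\theta^2)^{1-2/r}\norm{P_\kappa f}_r.
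\end{gathered}
\end{equation}

Put $M_\nu f=(w_\nu*\abs f^2)^{1/2}$, where $w_\nu=\nu^3\ip{\nu x}^{-4}$. For $r\ge2$, $\norm{M_\nu f}_r$ is comparable to $\nu^{3/2-3/r}$ times the $\ell^r$ sum of the $L^2$ norms of $f$ on cubes of side $1/\nu$. Moreover $\abs{P_\nu(fg)}\lesssim M_\nu f\,M_\nu g$, and $\abs f\lesssim M_\lambda f$ if $f$ has frequency $\lambda$.

We call $(p,r)$ \emph{admissible} if $1/p+1/r=1/2$ and $p\ge p_0$. The number $p_0\in(2,12/5]$ is fixed at the end of Section \ref{res}.

\begin{definition}
For a wave $f$ of frequency $\lambda$, possibly $\ell^2$ valued, set
\begin{align*}
\norm f_X&=\norm{\tilde f}_{L^\infty L^2}+\sup_{h\ne0}\abs h^{-1/2}\norm{\tilde f(\cdot+h)-\tilde f}_{L^2L^2},\\
\norm f_{Y_\lambda}&=\sup_{\nu\le\lambda}\ \sup_{(p,r)\text{ admissible}}(\lambda\nu)^{-1/p}\norm{M_\nu f}_{L^pL^r}.
\end{align*}
\end{definition}

The second norm is a version of the improved Strichartz norm of Klainerman and Tataru \cite{KT}. It gives $\norm f_{L^pL^r}\lesssim\lambda^{2/p}\norm f_{Y_\lambda}$. The first gives $\norm{Q_{\ge d}f}_{L^2L^2}\lesssim d^{-1/2}\norm f_X$. Both $Q_{<d}$ and multiplication by the indicator of a time interval are bounded on $X$. So is the map $f\mapsto(P_\kappa f)_\kappa$, even if each component is translated in space by a different amount.

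\begin{definition}
Let $0<\eta\le1/2$. An \emph{$\eta$-family} at frequency $\mu$ is a finite family $(\chi_j,v_j)$ with these properties:
\begin{itemize}
\item $\chi_j$ is a symbol supported in $\abs\xi\approx\mu$, with $\norm{\check\chi_j}_1\le1$ and $\abs{\partial^{\mathbf n}\chi_j}\le(\eta\mu)^{-\abs{\mathbf n}}$ for $\abs{\mathbf n}\le200$;
\item $(v_j)$ is an $\ell^2$ valued wave of frequency at least $\mu$, with $\norm{(v_j)}_X\le1$;
\item the directions of $v_j$ have distance at least $\eta$ from those of $\operatorname{supp}\chi_j$.
\end{itemize}
For a wave $f$ of frequency $\mu$, whose sign is used to define the directions of $\operatorname{supp}\chi_j$, let $\norm f_{Z_\mu}$ be the least constant such that
\begin{equation}\label{Z}
\sum_j\iint\abs{\chi_j(D)f}^2(M_\nu v_j)^2\,dx\,dt\le\mu\nu\log(1/\eta)\norm f_{Z_\mu}^2
\end{equation}
for all $\eta$, all $\eta$-families and all $\eta\mu\le\nu\le\mu$. Put $S_\mu=X\cap Y_\mu\cap Z_\mu$.
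\end{definition}

All these norms are translation invariant and scale like $L^\infty L^2$.

\section{Null structure}

For three directions put $\Theta^2=\sum_{i<j}\abs{\omega_i-\omega_j}^2$.

\begin{lemma}\label{alg}
\textup{(i)} $\ip{N(a,a),a}=0$ for real $a$.

\textup{(ii)} $N$ and $N'$ vanish on $V_\omega\times V_\omega$.

\textup{(iii)} If $a_i\in V_{\omega_i}$, then $\abs{\ip{N(a_1,a_2),a_3}}\lesssim\Theta^2\abs{a_1}\abs{a_2}\abs{a_3}$.
\end{lemma}

\begin{proof}
The maps $\Gamma(\mathsf X)$ are skew and commute with the $\alpha^j$. The matrix $\rho'(\mathsf X)J$ is symmetric, while $\xi\times$ is skew. So the only nonzero terms in $\ip{N(a,a),a}$ are $-\ip{\rho'(q_0)G,G}$ and $\ip{\Sigma(G,G),q_0}$. They cancel, which proves (i).

Next we show that
\begin{equation}\label{orth}
\Pi(-\omega)\Pi(\omega')=O(\theta^2),\qquad\theta=\abs{\omega-\omega'}.
\end{equation}
For $b\in V_{\omega'}$ we have $2\Pi(-\omega)b=\Pi(-\omega)\,\alpha\cdot(\omega'-\omega)b$. Write $\omega'-\omega=e+O(\theta^2)$ with $e\perp\omega$, and $b=\Pi(\omega)b+O(\theta\abs b)$. By inspection, $\alpha\cdot e$ maps $V_\omega$ into the kernel of $\alpha\cdot\omega$. This gives \eqref{orth}.

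The symmetric part $\beta$ of $\rho'(\mathsf X)$ anticommutes with $J$. Hence $\beta\Pi(\omega)=\Pi(-\omega)\beta$ on Maxwell fields. By \eqref{orth}, $\Sigma=O(\abs{\omega_1-\omega_2}^2)$ on $V_{\omega_1}\times V_{\omega_2}$.

If $a_1\in V_{\omega_1}$ has first component $\mathsf X$, the other terms of $N$ are multiples of
$$
\mathcal R(\mathsf X)(1-\alpha\cdot\omega_1)a_2=\mathcal R(\mathsf X)\bigl(\Pi_0(\omega_1)+2\Pi(-\omega_1)\bigr)a_2
$$
and of the same expression with $a_1,a_2$ exchanged. This vanishes if $\omega_1=\omega_2$. Also $\Pi_0$ commutes with $\mathcal R(\mathsf X)$, and $\Pi_0(\omega_1)a_i=O(\Theta\abs{a_i})$. With \eqref{orth} we get (iii), and (ii) for $N$. The claim for $N'$ is immediate from \eqref{con}.
\end{proof}

Define a matrix $\mathcal A(a)$, skew-symmetric and linear in $a$, by
$$
\mathcal A(a)b\cdot v=N(a,v)\cdot b-N(a,b)\cdot v.
$$
Polarizing (i) gives the duality identity
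\begin{equation}\label{dual}
2N(a,b)\cdot v=-\mathcal A(a)b\cdot v-N(b,v)\cdot a.
\end{equation}
We shall apply it with $a$ of low frequency, $b$ of high frequency, and $v$ a test function. The last term then contains the null form $N(b,v)$ of two nearly parallel waves. What remains is a skew-adjoint potential.

Consider now three waves, of frequencies $\nu\lesssim\lambda$, $\lambda$ and $\lambda$, and a form
$$
\Lambda(f_1,f_2,f_3)=\int_{\xi_1+\xi_2+\xi_3=0}m(\xi_1,\xi_2)\bigl(\hat f_1(\xi_1),\hat f_2(\xi_2),\hat f_3(\xi_3)\bigr).
$$
Here $m$ is a bump on $\abs{\xi_1}\approx\nu$, $\abs{\xi_2}\approx\abs{\xi_3}\approx\lambda$, with values in trilinear forms. We call $\Lambda$ \emph{null} if $m$ and its gradient vanish wherever $\omega_1=\omega_2=\omega_3$. By Lemma \ref{alg}(iii), $N$ and $\mathcal A$ give null forms once the projections $\Pi(\omega_i)$ are inserted. Write $\Lambda=\sum_{\theta\le1}\Lambda_\theta$, where $\Lambda_\theta$ is smoothly localized to $\Theta\approx\theta$.

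\begin{lemma}\label{ang}
If $\Lambda$ is null, there are measures $\mathfrak m_\kappa$ of mass $O(1)$ such that
\begin{equation}\label{rep}
\Lambda_\theta(f_1,f_2,f_3)=\theta^2\sum_{\kappa\in\mathcal K_\theta}\iint\prod_{i=1}^3P_\kappa f_i(x-y_i)\,dx\,d\mathfrak m_\kappa(y).
\end{equation}
If $\xi_i=r_i\omega_i$ with $r_i\in\R$ and $\sum\xi_i=0$, then for $i\ne j$
\begin{equation}\label{reson}
\abs{r_1+r_2+r_3}\ge\tfrac14\min(\abs{r_i},\abs{r_j})\abs{\omega_i-\omega_j}^2.
\end{equation}
In particular $\int\Lambda_\theta\,dt=0$ if $Q_{<c\nu\theta^2}$ is applied to all three waves and one of them is integrable in time.
\end{lemma}

\begin{proof}
Localize $\omega_2$ to $\kappa$. Then $\xi_1$ and $\xi_2$ lie in boxes of dimensions $\nu\times(\nu\theta)^2$ and $\lambda\times(\lambda\theta)^2$ along the axis of $\kappa$. For small $\theta$, the symbol vanishes to second order when the transversal components of $\xi_1,\xi_2$ are zero. By Taylor's formula the localized symbol is $\theta^2$ times a bump on these boxes, and \eqref{rep} follows. Finally, \eqref{reson} follows from $(r_1+r_2)^2-r_3^2=r_1r_2\abs{\omega_1-\omega_2}^2$ and $\abs{r_3}\le\abs{r_1}+\abs{r_2}$.
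\end{proof}

\section{Some properties of $X$ and $S_\lambda$}

We use the spaces $U^2$ and $V^2$. The first is generated by the atoms $\sum\one_{I_n}z_n$, with disjoint intervals $I_n$ and $\sum\norm{z_n}_2^2=1$. The second consists of the functions of bounded quadratic variation. If $z$ is absolutely continuous, $z'\in L^1L^2$ and $z(-\infty)=0$, then by \cite[Theorem 2.8 and Proposition 2.10]{HHK}
\begin{equation}\label{UV}
\norm z_{U^2}=\sup_{\norm v_{V^2}\le1}\Bigl|\int\ip{z',v}\,dt\Bigr|.
\end{equation}
For profiles we have $U^2\subset V^2\subset X$. The last inclusion follows by summing increments along $t+h\mathbb Z$ and integrating over $0<t<h$.

\begin{lemma}\label{flux}
Let $(\chi_j,v_j)$ be an $\eta$-family at frequency $1$, and let $\Omega_j\subset S^2$ be the $\eta/2$-neighborhood of the directions of $\operatorname{supp}\chi_j$. For $R\ge C\eta^{-2}$ put
$$
\mathcal C_j=\{(t,x):R\le\abs t\le2R,\ \operatorname{dist}(x,t\Omega_j)\le R^{1/10}\}.
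$$
Then $\sum_j\iint_{\mathcal C_j}\abs{v_j}^2\lesssim\eta^{-C}R^{3/5}$.
\end{lemma}

\begin{proof}
First let $v=v_j$ be a free wave of frequency $\lambda\ge1$. Let $\omega(D)$ be the multiplier given by its direction, and put $\omega_x=\operatorname{sgn}(t)x/\abs x$. The energy identity for $\abs D^{-1}v$ bounds the integral of $\abs{(\omega(D)-\omega_x)v}^2$ over each cone $\abs x-\abs t=\text{const}$ by $C\norm{v(0)}_2^2$.

For $(t,x)\in\mathcal C_j$, the vector $\omega_x$ has distance at least $\eta/4$ from the directions of $v$. We can therefore recover $v$ from $(\omega(D)-\omega_x)v$ by a multiplier with kernel $O(\eta^{-C}\lambda^3\ip{\lambda\cdot}^{-10})$. Since $\abs{\omega_x-\omega_y}\lesssim\abs{x-y}/R$, we obtain
$$
\abs{v(t,x)}^2\lesssim\eta^{-C}\int\lambda^3\ip{\lambda(x-y)}^{-8}\Bigl(\abs{[(\omega(D)-\omega_y)v](t,y)}^2+R^{-2}\abs{v(t,y)}^2\Bigr)dy.
$$
Integration over $\mathcal C_j$ gives the bound $\eta^{-C}R^{1/10}\norm{v(0)}_2^2$.

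In general, divide the time range into intervals of length $h=R^{1/2}$, and replace the profile on each interval by its average. By the definition of $X$, the squared $L^2L^2$ norm of the error is $O(h)$. There are $O(R^{1/2})$ intervals, and the estimate for free waves applies on each.
\end{proof}

For the rest of this section waves have sign $+$, and $I=[0,T]$. The profile of an operator $A(t)$ on $L^2$ is $e^{it\abs D}A(t)e^{-it\abs D}$. We say that $A$ \emph{oscillates at rate $d$} if its profile has time frequencies $\abs\tau\ge d$. Put
$$
\norm F_{X'}=\sup_{\norm v_X\le1}\Bigl|\int_I\ip{F,v}\,dt\Bigr|,\qquad\norm A_{\mathcal M}=\sup_{\norm v_X\le1}\bigl(\norm{Av}_{L^2L^2}+\norm{A^*v}_{L^2L^2}\bigr).
$$
If $A$ is bounded and oscillates at rate $d$, then
\begin{equation}\label{osc}
\Bigl|\int_I\ip{Af,g}\,dt\Bigr|\lesssim d^{-1/2}\norm A_{\mathcal M}\norm f_X\norm g_X.
\end{equation}
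To see this, split $f$ and $\one_Ig$ with $Q_{<d/4}$. The term with two low modulations vanishes.

Let $\mathcal H\subset L^2$ consist of the functions with Fourier support in $1/8\le\abs\xi\le8$, and let $\delta=10^{-3}$. For dyadic $d\le1$, let $A_d(t)$ be skew-adjoint, vanish on $\mathcal H^\perp$, and oscillate at rate $cd$. Put
$$
\Phi_d(t)=\int h_{cd}(s)e^{-is\abs D}A_d(t-s)e^{is\abs D}\,ds.
$$
This operator is skew-adjoint, and the derivative of its profile is the profile of $A_d$. We assume that
\begin{equation}\label{H1}
\norm{A_d(t)}\lesssim d,\qquad\norm{A_d}_{\mathcal M}\le d^{1/2}b_d,\qquad\sum b_d^2\ll1.
\end{equation}
We also assume that, for some $\varphi\in L^4\cap L^\infty(\R)$ of norm $O(1)$, the kernel $K_d$ of $\Phi_d(t)$ satisfies
\begin{equation}\label{H2}
\abs{K_d}\lesssim d^{-\delta}\ip{x-x'}^{-200},\qquad\abs{(\nabla_x+\nabla_{x'})K_d}\lesssim d^{1/2}\varphi(t)\ip{x-x'}^{-200}.
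\end{equation}

\begin{lemma}\label{lin}
If $f\in C(\R;\mathcal H)$, $F\in L^1(I;\mathcal H)$ and $L_+f=\one_I(F-\sum_dA_df)$, then, uniformly in $T$,
$$
\norm f_{S_1}\lesssim\norm{f(0)}_2+\norm F_{X'}.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: the gauge.} The terms with $d<d_1$ contribute $O(Td_1\norm f_X)$ to $\norm F_{X'}$. We may therefore assume that there are finitely many terms. Define the unitary operator
$$
U=e^{-\Phi_1}e^{-\Phi_{1/2}}e^{-\Phi_{1/4}}\cdots=U_{\ge d}U_{<d},
$$
where the subscripts indicate which factors are kept. Put $W_{d,\tau}=e^{-\tau\Phi_d}U_{<d}$ for $0\le\tau\le1$. In this step all functions and operators are replaced by their profiles. Then
\begin{equation}\label{dU}
U'=-\sum_d\int_0^1UW_{d,\tau}^*A_dW_{d,\tau}\,d\tau,\qquad\norm{\Phi_d}_{\mathcal M}\lesssim d^{-1/2}b_d.
\end{equation}
Each $\Phi_d$ is bounded on $X$, so the supremum $\mathfrak X$ of the norms of the $W_{d,\tau}$ on $X$ is finite.

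Let $W$ be one of these operators, and let $W_{<d}$ keep only its factors of index less than $d$. Telescoping and differentiating, we find for $\norm v_X\le1$ that
\begin{equation}\label{tel}
\norm{(W-W_{<d})v}_{L^2L^2}\lesssim\mathfrak X\sum_{d'\ge d}d'^{-1/2}b_{d'},\qquad\norm{W_{<d}'v}_{L^2L^2}\lesssim\mathfrak X\sum_{d'<d}d'^{1/2}b_{d'}.
\end{equation}
Apply this to translates of $v$, with $d\approx1/\abs h$. It gives
$$
\norm{(W(\cdot+h)-W)v}_{L^2L^2}\lesssim\mathfrak X\abs h^{1/2}\sup b_d.
$$
Hence $\mathfrak X\le1+C\mathfrak X\sup b_d$, so $\mathfrak X\le2$.

Put $z=U^*f$ on $I$, and extend $z$ by constants. By \eqref{dU}, on $I$ we have
$$
\ip{z',v}=\ip{F,Uv}-\sum_d\int_0^1\bigl(\ip{A_dUz,Uv}-\ip{A_dW_{d,\tau}z,W_{d,\tau}v}\bigr)d\tau.
$$
The bracket equals
$$
-\ip{(U-W_{d,\tau})z,A_dUv}+\ip{A_dW_{d,\tau}z,(U-W_{d,\tau})v}.
$$
By \eqref{H1} and \eqref{tel}, the time integral of the sum is at most
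$$
C\sum_{d'\ge d}(d/d')^{1/2}b_db_{d'}\norm z_X\norm v_X\ll\norm z_X\norm v_X.
$$
Now \eqref{UV} gives $\norm{z-z(0)}_{U^2}\lesssim\norm{f(0)}_2+\norm F_{X'}$. This proves the $X$ estimate.

The other two norms are suprema of $L^p_t$ norms with $p\ge2$. By the atomic structure of $U^2$, it remains to bound them for $U(t)e^{-it\abs D}z_0$ with $z_0\in\mathcal H$. The case $U=1$ covers $t\notin I$.

\emph{Step 2: dispersion.} Let $P$ be a bump multiplier, supported in an annulus, that equals one on $\mathcal H$. It commutes with $U$, and we insert it freely. Put
$$
\mathcal E(t,s)=PU(t)e^{-i(t-s)\abs D}U(s)^*P,\qquad R=\abs{t-s}.
$$
We claim that for cubes $B,B'$ of side $\ell\ge1$,
\begin{equation}\label{disp}
\norm{\one_B\mathcal E(t,s)\one_{B'}}_{L^2\to L^2}\lesssim\min(1,\ell^2/R).
\end{equation}
Assume $R\ge1$, and put $d_0\approx R^{-3}$, $W=U_{\ge d_0}$ and $\ell_0=d_0^{-\delta}$. The profile of $U_{<d_0}$ has derivative $O(d_0)$, so
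\begin{equation}\label{trunc}
\mathcal E(t,s)=PW(t)e^{-i(t-s)\abs D}W(s)^*P+O_{L^2\to L^2}(R^{-2}).
\end{equation}

By \eqref{H2}, an $n$-fold commutator of $\Phi_d$ with the coordinate functions has norm $O(d^{-\delta})$ for $n\le100$. By Duhamel's formula and the Leibniz rule, the same commutator of a product of consecutive factors $e^{\pm\tau\Phi_{d'}}$ with $d'\ge d$ has norm $O(d^{-n\delta})$. Such products are therefore bounded in the norms
$$
\norm g_{y,\ell}=\norm{\ip{(x-y)/\ell}^{20}g}_2\qquad\text{when }\ell\ge d^{-\delta}.
$$
By Bernstein's inequality, the kernel of $PW$ is $O(\ip{(x-x')/\ell_0}^{-100})$.

Take unit vectors supported in $B'$ and $B$, and let $y_1,y_2$ be the centers of these cubes. Apply $W(s)^*P$ and $W(t)^*P$ respectively, and call the results $g_1,g_2$. We must estimate $\ip{e^{-i(t-s)\abs D}g_1,g_2}$.

If $\ell_0\le\ell$, then $\norm{g_i}_{y_i,\ell}\lesssim1$. The kernel of $Pe^{-i(t-s)\abs D}$ is $O(R^{-1}\ip{\abs x-R}^{-100})$, so Schur's test gives the bound $\ell^2/R$.

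If $\ell_0>\ell$, then $\norm{g_i}_{y_i,\ell_0}\lesssim1$. Thus the derivatives of order $n\le10$ of $e^{iy_i\cdot\xi}\hat g_i$ are $O(\ell_0^{3/2+n})$. Use stationary phase on the spheres $\abs\xi=\text{const}$ if $\abs{y_1-y_2}\ge R/2$, and radial integration by parts otherwise. The pairing is bounded by
$$
\frac CR\sup_\omega\int_\R\abs{\hat g_1(r\omega)}\abs{\hat g_2(r\omega)}\,dr+C\ell_0^{13}R^{-2}.
$$
The last term is $O(1/R)$. It suffices to show that $\norm{\hat g_i}_{L^2(\R\omega)}\lesssim\ell$.

In $W^*$ the factors act in order of decreasing $d$. After those with $d^{-\delta}\le\ell$ have acted, the norm $\norm\cdot_{y_i,\ell}$ is still $O(1)$. The required bound then holds by Plancherel's theorem on the line and Cauchy-Schwarz in the two transversal variables.

For a later factor, let $g$ be the current function and put $g^\tau=e^{\tau\Phi_d}g$. Let $\Phi_d^\circ$ be convolution with $x\mapsto K_d(y_i+x/2,y_i-x/2)$. Its symbol is a skew-Hermitian matrix, and \eqref{H2} gives
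$$
\norm{(\Phi_d-\Phi_d^\circ)g^\tau}_1\lesssim d^{1/2}\norm{\ip{x-y_i}g^\tau}_1\lesssim d^{1/2-5\delta/2}.
$$
So this factor changes $\abs{\hat g(\xi)}$ by $O(d^{1/3})$, uniformly in $\xi$. These errors are summable, and \eqref{disp} is proved.

Now interpolate \eqref{disp}, for $\ell=1/\nu$, with the $L^2$ bound. We see that $\mathcal E(t,s)$ maps $\ell^{r'}L^2$ to $\ell^rL^2$, over cubes of side $\ell$, with norm $O((\ell^2/R)^{2/p})$. The $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality give the $Y_1$ estimate.

\emph{Step 3: the bilinear estimate.} Fix an $\eta$-family and $\eta\le\nu\le1$. Put
$$
\mathcal B(t)g=\bigl(M_\nu v_j(t)\cdot\chi_j(D)g\bigr)_j\in\ell^2L^2.
$$
By $TT^*$ we must show that the operator on $L^2_t\ell^2L^2$ with kernel $\mathcal B(t)\mathcal E(t,s)\mathcal B(s)^*$ has norm $O(\nu\log(1/\eta))$.

We have $\norm{\mathcal B(t)g}\lesssim\norm{M_\nu g}_\infty$. By \eqref{disp} the kernel has norm $O(\min(\nu^3,\nu/R))$. This suffices for $R\le R_0:=\eta^{-C_0}$, with any fixed $C_0$.

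For $R>R_0$ use \eqref{trunc}. Its error term contributes $O(1/R_0)$. Write $\chi_jW=W\chi_j+[\chi_j,W]$ on the left, and do the same on the right.

By \eqref{H2}, $\norm{[\chi_j,\Phi_d(t)]}\lesssim\eta^{-C}d^{1/2}\varphi(t)$. So the kernel of $[\chi_j,W(t)]$ is bounded by $C\eta^{-C}\min(\varphi(t),\ip{(x-x')/\ell_0}^{-100})$. The terms containing a commutator therefore have kernels of size
$$
\eta^{-C}R^{-1+18\delta}\bigl(\varphi(t)^{1/2}+\varphi(s)^{1/2}\bigr).
$$
Recall that $\sum_j\norm{M_\nu v_j(t)}_2^2\lesssim1$. By H\"older's and Young's inequalities, with $\varphi^{1/2}\in L^8$ and the power of $R$ in $L^{8/7}$, these terms contribute $O(\eta^{-C}R_0^{-1/10})$.

The remaining term is $W(t)\chi_je^{-i(t-s)\abs D}\chi_{j'}^*W(s)^*$. The kernel of its middle part is $O(1/R)$. By nonstationary phase it is also
$$
O\bigl(\eta^{-C}\ip{\operatorname{dist}(x-x',(t-s)(\Omega_j\cap\Omega_{j'}))}^{-100}\bigr).
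$$
Hence the full kernel is $O(R^{-1+18\delta})$ where this distance is at most $R^{1/10}$, and $O(\eta^{-C}R^{-2})$ elsewhere. Apply Schur's test with the weights $M_\nu v_j$, and Lemma \ref{flux} to translates of the $v_j$. The contribution is at most
$$
C\eta^{-C}\sum_{\text{dyadic }R\ge R_0}\bigl(R^{-1+18\delta+3/5}+R^{-1}\bigr).
$$
If $C_0$ is large, all contributions from $R>R_0$ are $O(\eta)=O(\nu)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We consider positive times; negative times are treated in the same way. Let $u$ be an $H^\infty$ solution on $I=[0,T]$. Extend $u^\pm$ outside $I$ as free waves, and extend $u^0$ by zero. Put
$$
n_\lambda=\lambda^{1/2}\Bigl(\sum_\pm\norm{u^\pm_\lambda}_{S_\lambda}+\norm{u^0_\lambda}_{L^\infty L^2}+\lambda^{1/2}\norm{u^0_\lambda}_{L^2L^2}\Bigr),
$$
and introduce the envelope
$$
c_\lambda=\sup_\mu\min\bigl((\lambda/\mu)^{1/20},(\mu/\lambda)^2\bigr)n_\mu.
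$$
Bernstein's inequality gives $\norm{u_\lambda^0}_{Y_\lambda}\lesssim\lambda^{-1/2}n_\lambda$. By Lemma \ref{lin} with $A_d=0$, the norm $\norm n_{\ell^2}$ is finite and continuous in $T$. It is $O(\norm{u(0)}_{\dot H^{1/2}})$ at $T=0$. Assuming that $\norm n_{\ell^2}\le\varepsilon\ll1$, we shall prove
\begin{equation}\label{goal}
n_\lambda\lesssim\lambda^{1/2}\norm{u_\lambda(0)}_2+\varepsilon c_\lambda.
\end{equation}
It follows that $c_\lambda$ is bounded by a constant times the corresponding envelope of the data. A continuity argument then gives the estimates in Theorem \ref{main} on $I$. In particular $u$ stays bounded, so the solution is global.

We begin with two estimates that need no null structure:
\begin{equation}\label{prod}
\begin{aligned}
\norm{\one_IP_\lambda(u\otimes u)}_{L^sL^{s'}}&\lesssim\varepsilon\lambda^{2/s-1}c_\lambda\quad(\tfrac65\le s\le2),\\
\norm{\one_IP_\lambda(u\otimes u)}_{L^\infty L^2}&\lesssim\varepsilon\lambda^{1/2}c_\lambda.
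\end{aligned}
\end{equation}
For the first, two factors of frequency $\mu\gtrsim\lambda$ are estimated with $M_\lambda$ in $L^{2s}L^{2s'}$. This gains $(\lambda/\mu)^{1/s'}$. For frequencies $\mu\ll\lambda$ and $\lambda$, use $L^3L^6\times L^6L^3$ when $s=2$, use $L^{12/5}L^{12}$ twice when $s=6/5$, and interpolate. This gains at least $(\mu/\lambda)^{1/6}$. The second estimate follows from Bernstein's inequality.

By \eqref{split} and \eqref{prod}, the elliptic part obeys \eqref{goal}, and
\begin{equation}\label{ell}
\norm{u^0_\lambda}_{L^{3/2}L^3}\lesssim\lambda^{-2/3}c_\lambda.
\end{equation}
Next let $f=u^\pm_\lambda$ with any $d$, or $f=\one_Iu_\lambda^\pm$ with $d\le\lambda$. Then
\begin{equation}\label{high}
\Bigl\|\Bigl(\sum_{\kappa\in\mathcal K_\theta}\norm{P_\kappa Q_{\ge d}f}_3^3\Bigr)^{1/3}\Bigr\|_{L^{3/2}_t}\lesssim\lambda^{-2/3}\Bigl(\frac\lambda d\Bigr)^{3/4}\Bigl(1+\frac{\lambda\theta^2}d\Bigr)^{1/3}c_\lambda.
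\end{equation}
Indeed, the norm in $L^2_t\ell^2_\kappa L^2$ is $O((d\lambda)^{-1/2}c_\lambda)$. By \eqref{Qd}, \eqref{caps} and \eqref{prod}, the norm in $L^{6/5}_t\ell^6_\kappa L^6$ is $O(d^{-1}\lambda^{2/3}(1+\lambda\theta^2/d)^{2/3}c_\lambda)$. The jumps of $\one_I$ obey the same bound, by Bernstein's inequality. The geometric mean of the two bounds is \eqref{high}.

It remains to prove \eqref{goal} for the waves. By scaling and conjugation it suffices to treat $u_1^+$. Let $\tilde P$ be a real bump multiplier with range in $\mathcal H$, equal to one for $1/4\le\abs\xi\le4$. Put
$$
\T[a]=\tilde P\Pi_+\mathcal A(a)\Pi_+\tilde P.
$$
This operator is skew-adjoint when $a$ is real. Define $F$ on $I$ by
$$
L_+u_1^++\sum_{\nu\le c}\T[u_\nu]u_1^+=F.
$$
For an operator $A(t)$, let $\pert A$ be the least constant such that
$$
\Bigl|\int_I\ip{Af,g}\,dt\Bigr|\le\pert A\min\bigl(\norm f_{S_1}\norm g_X,\ \norm f_X\norm g_{S_1}\bigr).
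$$
We shall show that
\begin{gather}
\norm F_{X'}\lesssim\varepsilon c_1,\label{A}\\
\sum_{\nu\le c}\T[u_\nu]=\sum_{d\le1}A_d+A'\quad\text{on }I,\qquad\pert{A'}\lesssim\varepsilon,\label{B}
\end{gather}
where the $A_d$ satisfy the hypotheses of Lemma \ref{lin} with
$$
b_d\lesssim\sum_{\theta\le1}\theta^{1/2}c_{d/\theta^2}.
$$
Since $\norm b_{\ell^2}\lesssim\varepsilon$, Lemma \ref{lin} then gives \eqref{goal}.

Scattering also follows. For data in $H^\infty$, the sum $\sum c_\lambda$, and hence $\sum b_d$, is bounded independently of $T$. By \eqref{osc}, so is $\norm{L_\pm u_\lambda^\pm}_{X'}$. By \eqref{UV}, the profile of $u^\pm_\lambda$ has bounded quadratic variation on $[0,\infty)$, and so it converges. Each $u^0_\lambda$ is square integrable and Lipschitz in time, so it tends to zero. The envelope allows us to sum over $\lambda$.

\subsection{Proof of \eqref{A}}

Pair $F$ with a test function $v$ that is supported in $I$ and has $\norm v_X\lesssim1$. Split each input into dyadic pieces and into its three parts. We obtain trilinear terms with input frequencies $\mu_1,\mu_2$ and test frequency $\mu_3$.

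Rescale so that the two highest frequencies are $\approx1$, and call the lowest one $\nu$. It suffices to bound $\mu_3^{1/2}$ times each term by $C\nu^{1/12}c_{\mu_1}c_{\mu_2}$. The sum then converges to $O(\varepsilon c_1)$ by the properties of the envelope. We omit the factor $c_{\mu_1}c_{\mu_2}$ below.

The symbol is $\nu$ times a bump in the following situations.
\begin{itemize}
\item[(a)] $\nu\approx1$.
\item[(b)] One input has frequency $\nu\ll1$, and the other is part of $u^+$. By \eqref{dual}, subtracting $\T$ leaves a commutator with $P_1$ and the term $N(u^+,\bar v)\cdot u_\nu$. The two high frequency directions differ by $O(\nu)$, so Lemma \ref{alg}(ii) applies to the latter.
\item[(c)] $\mu_3=\nu\ll1$, and the inputs are waves of opposite sign. Their directions differ by $O(\nu)$, and Lemma \ref{alg}(ii) applies again.
\end{itemize}
When all three factors are waves, these forms are moreover $\nu$ times null forms.

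\emph{An elliptic input.} Put it in $L^{3/2}L^3$, the other input in $L^3L^6$, and $v$ in $L^\infty L^2$. If the elliptic input has frequency $\approx1$, then \eqref{ell} gives $\nu^{1/6}$ or better. If it has frequency $\nu$ and we are in case (b), we get $\nu\cdot\nu^{-2/3}$. The case of a low elliptic input and a high input in $u^-$ is treated last.

\emph{Three waves, in cases (a), (b), (c).} Apply Lemma \ref{ang} with $d=c\nu\theta^2$. By inclusion and exclusion, each factor is either unchanged or carries $Q_{\ge d}$, and at least one carries $Q_{\ge d}$. We use \eqref{rep} and \eqref{caps} in three ways.

If at least two factors carry $Q_{\ge d}$, put two of them in $L^2L^2$ and the third in $L^\infty L^2$. Bernstein's inequality on the lowest frequency costs $\nu^{3/2}\theta$. If only $v$ carries $Q_{\ge d}$, put both inputs in $L^4L^4$. If only one input carries it, use \eqref{high}, and put the other input in $L^3L^6$. In the last two cases the caps are summed by H\"older's inequality, with exponents $(4,4,2)$ and $(3,6,2)$.

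Including the factor $\nu\theta^2\mu_3^{1/2}$, the resulting bounds are
$$
\begin{array}{l|cc}
\text{position of }Q_{\ge d}&\text{an input has frequency }\nu&\mu_3=\nu\\\hline
\text{two or more factors}&\nu\theta&\nu^2\theta\\
\text{the test function}&\nu^{1/2}\theta&\nu\theta\\
\text{the low input}&\nu^{1/3}\theta^{1/2}&\\
\text{a high input}&\nu^{1/12}\theta^{1/2}&\nu^{5/12}\theta^{1/2}
\end{array}
$$
All of them are summable in $\theta$.

\emph{The two high frequency factors are waves with nearly opposite directions, and $\nu\ll1$.} This covers all remaining terms. The integral vanishes if $Q_{<c}$ is applied to all three factors; for an elliptic factor, $Q_{<c}$ means a cutoff in time frequency. At frequencies $\lesssim1$, the operator $Q_{<c}$ is bounded on every $L^pL^r$. So we may assume that one factor carries $Q_{\ge c}$.

If $\mu_3=\nu$, the H\"older estimates of the previous case give $\nu^{1/2}$. Otherwise let $a$ be the low input. If $v$ carries $Q_{\ge c}$, put $a$ in $L^3L^6$ and the high input in $L^6L^3$. If the high input carries it, use \eqref{high} and $a\in L^3L^6$. Both give $\nu^{1/6}$.

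Finally, $\norm{Q_{\ge c}a}_{L^{3/2}L^3}\lesssim1$. For a wave this follows from \eqref{high}. For the elliptic part it follows from the equation for $\partial_tu^0$, \eqref{prod}, and the bound $\norm a_{L^\infty L^3}\lesssim1$ for the jumps. The high input $f$ has $\norm{M_\nu f}_{L^3L^6}\lesssim\nu^{1/3}$, so this term is $O(\nu^{1/3})$. This proves \eqref{A}.

\subsection{Proof of \eqref{B}}

Use Lemma \ref{ang} to write $\T[u_\nu^\pm]=\sum_\theta\T_\theta[u_\nu^\pm]$. With $d=\nu\theta^2$, put
$$
O_{\nu,\theta}=\sum_\pm\T_\theta[Q_{<cd}u_\nu^\pm],\qquad\T^{\rm res}_\nu=\T[u_\nu^0]+\sum_{\pm,\theta}\T_\theta[Q_{\ge cd}u^\pm_\nu].
$$
Since $\T[u_\nu]$ is skew-adjoint, we may replace every piece by its skew-adjoint part. This affects none of the bounds below. In Section \ref{res} we prove
\begin{equation}\label{C}
\sum_{\nu\le c}\pert{\T_\nu^{\rm res}}\lesssim\varepsilon^2.
\end{equation}

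By \eqref{reson}, $O_{\nu,\theta}$ oscillates at rate $cd$. By \eqref{rep} and orthogonality of the caps,
$$
\norm{\T_\theta[a]}_{L^2\to L^2}\lesssim\theta^2\sup_\kappa\norm{P_\kappa a}_\infty.
$$
Bernstein's inequality then gives
$$
\norm{O_{\nu,\theta}(t)}\lesssim\varepsilon\theta d,\qquad\norm{\T_\theta[Q_{\ge cd}u_\nu^\pm]}_{\mathcal M}\lesssim d^{1/2}\theta c_\nu.
$$

The two high frequency directions in $\T_\theta$ differ by $O(\nu\theta)$. So in \eqref{rep} we may choose the cutoff on the low frequency factor to be separated by $c\theta$ from the other two cutoffs. Then \eqref{Z}, with $\eta\approx\theta$ and both frequency parameters equal to $\nu$, gives
$$
\norm{\T_\theta[u_\nu^\pm]}_{\mathcal M}\lesssim\theta^2\nu^{1/2}\bigl(\log(2/\theta)\bigr)^{1/2}c_\nu.
$$
Subtracting, we obtain $\norm{O_{\nu,\theta}}_{\mathcal M}\lesssim d^{1/2}\theta^{1/2}c_\nu$.

Fix a small $\delta'>0$. By \eqref{osc}, the terms with $\theta<\nu^{\delta'}$ satisfy $\sum\pert{O_{\nu,\theta}}\lesssim\varepsilon$. We put these terms and the $\T^{\rm res}_\nu$ into $A'$. Let $A_d$ be the sum of the remaining $O_{\nu,\theta}$ with $\nu\theta^2=d$. Then \eqref{H1} holds.

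To check \eqref{H2}, let $a=Q_{<cd}u_\nu^\pm$. Its contribution to $\Phi_d$ is an integral, against $h_{cd}(s)\,ds$, of bilinear multipliers acting on $a(t-s)$ and the argument. Their symbols have the form
$$
m_\theta(\xi_1,\xi)e^{-is(\abs{\xi+\xi_1}-\abs\xi)}.
$$
Each derivative $\partial_\xi$ or $\nu\partial_{\xi_1}$ costs at most $C\theta^{-2}\ip{ds}$. The kernel is therefore bounded by
$$
C\theta^{-C}\ip{x-x'}^{-200}\,\nu^{-1}\int d\,\ip{ds}^{-2}\norm{a(t-s)}_\infty\,ds.
$$
The operator $\nabla_x+\nabla_{x'}$ falls on $a$, and so removes the factor $\nu^{-1}$.

We have $\norm a_{L^\infty L^\infty}\lesssim\nu$. Writing $a=u_\nu^\pm-Q_{\ge cd}u_\nu^\pm$, we also have $\norm a_{L^4L^\infty}\lesssim\theta^{-C}\nu^{3/4}$. Since $\theta\ge d^{\delta'}$, the first bound in \eqref{H2} follows when $\delta'$ is small. The second holds with a time dependent factor $\varphi_d$ whose $L^4\cap L^\infty$ norm is $O(d^{2/3})$. We take $\varphi=\sum d^{-1/2}\varphi_d$.

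\section{Proof of \eqref{C}}\label{res}

Rescale so that $\nu=1$. The operators now act on waves of frequency $\lambda\gg1$, and $\pert\cdot$ is defined using $S_\lambda$. We denote a frequency of the argument by $\zeta$, and put $\hat\zeta=\zeta/\abs\zeta$.

Substitute \eqref{split} and \eqref{Qd} into $\T_1^{\rm res}$. The factor $\theta^2$ in \eqref{rep} compensates for the integral of $h_{c\theta^2}$. In the elliptic term and in the terms with $\theta\approx1$, decompose further according to the angle between $\hat\zeta$ and the line through the low frequency. Then $\T_1^{\rm res}$ is a sum over $\theta\le1$ of boundedly many operators of the form
\begin{equation}\label{form}
\mathcal P_\theta f(t)=\sum_{\kappa\in\mathcal K_\theta}\iint P_\kappa\bigl[P'_\kappa F(t-s,\cdot-y_1)\,P_\kappa f(t,\cdot-y_2)\bigr]\,d\mathfrak m_{\kappa,s}(y)\,d\mathfrak h(s).
\end{equation}
The measures have mass $O(1)$, and $\mathfrak h$ is positive. The function $F$ is $P_1N(\one_Iu,\one_Iu)$ or $P_1N'(\one_Iu,\one_Iu)$. The bump $P'_\kappa$ restricts to frequencies $\xi_0$ with $\abs{\xi_0}\approx1$ and $\abs{\xi_0\wedge\hat\zeta}\approx\theta$. By orthogonality and Bernstein's inequality,
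\begin{equation}\label{fixed}
\norm{\mathcal P_\theta(t)}\lesssim\int\sup_\kappa\norm{P'_\kappa F(t-s)}_\infty\,d\mathfrak h(s)\lesssim\theta^{2/r}\int\norm{F(t-s)}_r\,d\mathfrak h(s).
\end{equation}

Split $F$ into terms with inputs $a,a'$. Each input is $\one_I$ times one of the three parts of $u$, at frequencies $\mu\le\mu'$ respectively. Necessarily $\mu'\gtrsim1$, and either $\mu\approx\mu'$ or $\mu'\approx1$. Put $\sigma=\min(\mu,1/\mu')$. We shall prove that, for some $\gamma>0$, each term satisfies
\begin{equation}\label{D}
\pert{\mathcal P_\theta}\lesssim(\sigma\theta)^\gamma c_\mu c_{\mu'}.
\end{equation}
Summing over $\theta$, $\mu$, $\mu'$ and the original frequency $\nu$ then gives \eqref{C}, by Schur's test. We omit the factor $c_\mu c_{\mu'}$ from now on.

Suppose first that one input is elliptic. Estimate it by \eqref{ell}, and put the other in $L^3L^6$. Bernstein's inequality, applied to the output if $\mu\approx\mu'$ and to the low input otherwise, gives $\norm F_{L^1L^6}\lesssim\sigma^{1/3}$. So \eqref{D} follows from \eqref{fixed}.

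Suppose next that $\mu'\gg1$ and the inputs are waves of the same sign. By \eqref{high}, the terms in which an input carries $Q_{\ge c\mu'}$ are estimated in the same way. The remaining term oscillates at rate $c\mu'$. It has $\norm F_{L^2L^2}\lesssim1$, by the $L^4L^4$ bound. So \eqref{osc} and \eqref{fixed} give $\pert{\mathcal P_\theta}\lesssim\theta\mu'^{-1/2}$.

In all other cases both inputs are waves, and they have opposite signs if $\mu'\gg1$. By Lemma \ref{alg}(ii),
\begin{equation}\label{HH}
F=\frac1{\mu'}\int P_1\bigl(a(\cdot-y)\,a'(\cdot-y')\bigr)\,d\mathfrak m(y,y'),
\end{equation}
where $\mathfrak m$ has mass $O(1)$. Write the input frequencies as $\xi=r\omega$ and $\xi'=r'\omega'$, where $\omega,\omega'$ are the directions, and put
$$
\Omega=\abs{\zeta+\xi+\xi'}-\abs\zeta-r-r'.
$$

\begin{lemma}\label{nonres}
Let $\mathcal P$ be a piece of $\mathcal P_\theta$, obtained by inserting cutoffs in the spatial frequencies. Suppose that $\abs\Omega\ge d$ on its support, where $d\le\sigma$. Suppose also that, for arbitrary inputs of these frequencies,
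$$
\norm{\mathcal P(t)}\lesssim\beta\sigma^{-C}\int\norm{a(t-s)}_6\norm{a'(t-s)}_6\,d\mathfrak h(s).
$$
Then $\pert{\mathcal P}\lesssim\beta d^{-C}$.
\end{lemma}

\begin{proof}
Split both inputs with $Q_{<cd}$. Their frequencies lie between $d$ and $1/d$. By the $X$ and $Y$ bounds and Bernstein's inequality, all the resulting pieces have norm $O(d^{-C})$ in $L^3L^6\cap L^4L^6$. By \eqref{high}, the high modulation pieces also have norm $O(d^{-C})$ in $L^{3/2}L^6$. The terms containing such a piece are therefore bounded in $L^1_t$. The remaining term is bounded in $L^2_t$ and oscillates at rate $d/2$, so \eqref{osc} applies.
\end{proof}

\begin{lemma}\label{pair}
Let $\epsilon>0$ and $\eta=c\sigma\theta$. In the term of \eqref{form} with index $\kappa$, replace $F$ by $P_1(\chi_\kappa a\cdot\chi'_\kappa a')$, with arbitrary spatial translations of the two factors. Assume that $\chi_\kappa,\chi_\kappa'$ are multipliers with kernels of $L^1$ norm $O(1)$, and that their symbols are smooth at the scales $\eta\mu$ and $\eta\mu'$. If $p_0$ is sufficiently close to $2$, the resulting operator satisfies
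$$
\pert{\mathcal P}\lesssim\eta^{-\epsilon}\min(\mu,1)^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $\eta_1=\eta^{C_1}$, where $C_1$ is a large absolute constant. We estimate $\int_I\ip{\mathcal Pf,g}\,dt$.

Suppose that $\lambda\le\eta_1^{-2}$, and put $\epsilon'=1-2/p_0$. Estimate $M_1a$ and $M_1a'$ with the admissible pair whose time exponent is $p_0$. Estimate one of $f,g$ with the pair whose time exponent is $1/\epsilon'$, and put the other in $L^\infty L^2$. The sum over $\kappa$ costs $\theta^{-2\epsilon'}$. The result is
$$
(\lambda/\theta)^{2\epsilon'}\min(\mu,1)^{1/2-\epsilon'},
$$
which suffices if $\epsilon'$ is small.

Now let $\lambda>\eta_1^{-2}$. Split $f$ further into caps $\kappa'\in\mathcal K_{\eta_1}$. The output is then localized to the same caps, slightly enlarged. For each $\kappa'$, split each input into a \emph{parallel} part, with directions within $C\eta_1$ of $\kappa'$, and a \emph{transversal} part.

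Consider the term with two transversal parts $b,b'$. The kernel of $P_\kappa'$ can be absorbed into the translations. We then use
$$
\Bigl|\int P_1(bb')\,f\bar g\,dx\Bigr|\lesssim\norm{b\,M_1f}_2\norm{b'\,M_1g}_2
$$
and Cauchy-Schwarz in $t$ and in $j=(\kappa,\kappa')$. If $\mu<1$, then $\norm{b\,M_1f}_2\lesssim\norm{b\,M_\mu f}_2$, because $\abs b\lesssim M_\mu b$.

For fixed $s$, the translated pieces of $f$ and $g$ form, with the transversal cutoffs, bounded multiples of $c\eta_1$-families. Apply \eqref{Z} with $\nu=\min(\mu,1)$ for $a$ and $\nu=\min(\mu',1)$ for $a'$. This bounds the term by $C\log(1/\eta)\min(\mu,1)^{1/2}\norm f_X\norm g_X$.

In each other term some input is parallel, say $a$; the argument for $a'$ is the same. Then $\abs{\xi\wedge\hat\zeta}\lesssim\eta_1/\sigma\ll\theta$, so $\abs{\xi'\wedge\hat\zeta}\approx\theta$. We have
$$
\Omega=r(\omega\cdot\hat\zeta-1)+r'(\omega'\cdot\hat\zeta-1)+O(1/\lambda).
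$$
The first term is $O(\eta_1^2/\sigma)$. The second has modulus at least $c\theta^2/\abs{r'}\gtrsim\eta^2$. Hence $\abs\Omega\gtrsim\eta^2$.

Bernstein's inequality on the parallel factor shows that Lemma \ref{nonres} applies with $\beta=\eta_1^{1/3}$ and $d=c\eta^2$. These terms are $O(\eta)$ if $C_1$ is large.
\end{proof}

We can now prove \eqref{D}. Let $C_2$ be a large absolute constant. If $\theta\ge c\sigma^{C_2}$, then \eqref{HH} and Lemma \ref{pair} give
$$
\pert{\mathcal P_\theta}\lesssim(\sigma\theta)^{-\epsilon}\sigma^{1/2}.
$$
This implies \eqref{D} if $\epsilon$ is small in terms of $C_2$.

If $\theta<c\sigma^{C_2}$, put $\vartheta=\theta^{1/C_2}$, so that $\theta\ll\vartheta\le\sigma$. For each $\kappa$, split both inputs according to whether their directions lie within $\vartheta$ of the center $\omega_\kappa$ of $\kappa$.

When both do, write $\Pi(\omega)=\Pi(\omega_\kappa)+\vartheta\cdot(\text{a bump})$ on each input. Lemma \ref{alg}(ii) then yields a factor $\vartheta$. By Lemma \ref{pair}, this term is $O(\vartheta(\sigma\theta)^{-\epsilon})$.

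For the other terms, write $\xi+\xi'=r_0\omega_0$, with $\omega_0$ within $C\theta$ of $\omega_\kappa$. Then $\Omega=r_0-r-r'+O(\theta^2)$. One of $\omega,\omega'$ has distance at least $c\vartheta$ from $\omega_0$, so \eqref{reson} gives $\abs\Omega\gtrsim\sigma\vartheta^2\ge\vartheta^3$. By \eqref{fixed} with $r=3$, Lemma \ref{nonres} applies with $\beta=\theta^{2/3}$ and $d=c\vartheta^3$. These terms are $O(\theta^{2/3}\vartheta^{-C})=O(\theta^{1/3})$ if $C_2$ is large.

We fix $C_2$, then $\epsilon$, and then $p_0$. This proves \eqref{D}, and completes the proof of Theorem \ref{main}.

\end{document}
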